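\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{{\rm i}}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ran}{Ran}

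\begin{document}

\title[Generic non-reducibility]{Generic non-reducibility of the Schr\"odinger equation near Zoll and flat metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Schr\"odinger equation with a small potential, quasi-periodic in time, is known to be reducible on the standard torus and on Zoll manifolds. We prove that on every closed manifold of dimension at least two there is a nonempty open set of metrics in which reducibility fails generically, as soon as there are three frequencies. This set contains the flat tori, and its closure contains all Zoll metrics. For a generic metric in it, a generic smooth potential, and almost every coupling constant and frequency vector, the generic smooth solution is unbounded in $H^s$ for every $s>0$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a smooth closed Riemannian manifold of dimension $n\ge2$, with positive Laplace--Beltrami operator $\Delta_g$. We study the equation
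\begin{equation}\label{LS}\tag{LS}
\ii\pa_tu=\Delta_gu+\e V(\om t,x)u,\qquad V\in C^\infty(\T^d\times M;\R),\quad\om\in\R^d,
\end{equation}
where $\T=\R/2\pi\Z$. Feola, Gr\'ebert and Nguyen \cite{FGN} considered Zoll metrics, whose geodesics are all closed with one period. They proved that, for every small $\e$ and most $\om$, a quasi-periodic change of variables makes \eqref{LS} autonomous, so that Sobolev norms stay bounded. Their proof uses the special form of the spectrum of $\Delta_g$. We show that the conclusion itself depends on the special geometry: it is destroyed by arbitrarily small changes of the metric.

Let $p(x,\eta)=|\eta|_g^2$. Let $\Lambda\subset\{p=1\}$ be a smooth Lagrangian torus on which the flow of $p$ is smoothly conjugate to a linear flow with Diophantine frequency $\alpha$. Near $\Lambda$ there are Birkhoff coordinates $(\theta,\xi)\in\T^n\times\R^n$, with $\Lambda=\{\xi=0\}$ and
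\[
p=p_0(\xi)+O(|\xi|^\infty),\qquad p_0(\xi)=1+\alpha\cdot\xi+\tfrac12\langle A\xi,\xi\rangle+O(|\xi|^3).
\]

\begin{definition}
We denote by $\cK(M)$ the set of smooth metrics that have such a torus with the following two properties.

$({\bf K1})$ The restriction of the form $A$ to $\alpha^\perp$ is non-degenerate.

$({\bf K2})$ The projection $\Lambda\to M$ has a regular value whose preimage is nonempty and contains no pair of orthogonal covectors.
\end{definition}

Condition $({\bf K1})$ is the usual isoenergetic condition of KAM theory. The set $\cK(M)$ is open and nonempty in the $C^\infty$ topology (Proposition \ref{prop:K}). Sobolev norms are taken with respect to any fixed reference metric.

\begin{theorem}\label{thm:main}
Let $n\ge2$ and $d\ge3$. Let $\Phi:[0,\infty)\to[1,\infty)$ be nondecreasing, with $\Phi(t)=t^{o(1)}$ as $t\to\infty$. There is a residual subset of $\cK(M)\times C^\infty(\T^d\times M;\R)$ whose elements $(g,V)$ have the following property. For Lebesgue almost every $(\e,\om)\in\R\times\R^d$, the solutions of \eqref{LS} with initial data in a residual subset of $C^\infty(M)$ satisfy
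\[
\limsup_{t\to+\infty}\frac{\|u(t)\|_{H^s}}{\Phi(t)}=+\infty\qquad\text{for every }s>0.
\]
\end{theorem}

This excludes every conjugacy to a flow with bounded Sobolev norms, even a conjugacy that is far from the identity or loses finitely many derivatives. Together with Proposition \ref{prop:K} it gives the following.

\begin{corollary}
Let $d\ge3$. Every closed manifold of dimension at least two carries a smooth metric $g$ and a smooth potential $V$ such that, for almost every $\e$, equation \eqref{LS} is reducible only for a null set of frequencies. One can take $g$ arbitrarily $C^\infty$-close to any given Zoll metric, for instance the round metric of $\mathbb S^2$, or to any given flat metric on a torus.
\end{corollary}

The theorem says nothing about $d\le2$, or about metrics without invariant tori such as negatively curved ones.

\medskip

In dimension one, reducibility is well understood through KAM methods, also for unbounded perturbations (see for instance \cite{BG,BBM}). In higher dimension it was proved by Eliasson and Kuksin \cite{EK} on the standard torus for analytic potentials, by Gr\'ebert and Paturel \cite{GP} for the harmonic oscillator, and in \cite{FG,FGN} on spheres and Zoll manifolds. Slow growth of Sobolev norms is known in similar settings \cite{Bo,BGMR}. Whether small divisor theory extends to arbitrary compact manifolds is asked, for nonlinear equations, in \cite{BCP}. Unbounded solutions of linear equations were constructed in \cite{Bo,De,Ma}, among other works. These examples rely on specially chosen frequencies. We know of no earlier example of unbounded solutions of \eqref{LS} for a set of frequencies of positive measure.

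\medskip
\noindent{\bf Scheme of the proof.}
A smooth potential couples modes of very different energies only by terms that are smaller than any power of the energy. If Floquet states are well localized, such terms are resonant with summable probability. We defeat this mechanism by building, at high energy, a subsystem that resonates with \emph{every} energy for a time longer than any power.

Section \ref{sec:pump} describes this subsystem. It is a finite ladder of levels with a small rank one driving, tuned to a periodic approximation of three of the frequencies, as in Lochak's method \cite{Lo}. It has an almost invariant bundle with nonzero Chern number. It is therefore a topological pump in the sense of Thouless \cite{Th} and of \cite{MRH,CMC}. We extract the resonance from the trace of a flux operator, an idea used for quantum currents in \cite{ABJ}.

In Section \ref{sec:transfer} we place such ladders in the spectrum of the Laplacian. Near a resonance close to $\Lambda$, a tiny conformal change of $g$ acts as an arbitrary large one-dimensional potential. We choose this potential by inverse spectral theory. We then couple a state of much lower frequency to the ladders, and prove that enough mass is transferred. The higher order terms are controlled by a dyadic estimate in the spirit of Christ and Kiselev \cite{CK}. Section \ref{sec:proof} concludes with a Baire argument.

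\medskip
\noindent{\bf Notation.} We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of the large parameter $N$ below, and $a\asymp b$ if $a\lesssim b\lesssim a$.

\section{Functional setting}

\subsection{Asymptotic conventions}
The construction depends on a parameter $N\to\infty$. The quantities
\[
Q,\quad\rho_0,\quad\rho_1,\quad\rho,\quad\la,\quad T
\]
are fixed powers of $N$, chosen in this order. A quantity is \emph{negligible} if it is $O(N^{-k})$ for every $k$; for a function we require this of all derivatives. For unitary evolutions, a negligible error in the equation has a negligible effect up to time $T$. Asymptotic expansions are stopped at an order that tends to infinity slowly with $N$.

We write $b\in\cS(\rho)$ if $\|\pa^\beta b\|_\infty\le C_\beta\rho^{|\beta|}$ for all $\beta$. We call $b$ \emph{moderate} if $b\in N^C\cS(N^C)$. The exponent in $N^C$, and hence in the word ``moderate'', never depends on $\rho_1,\rho,\la,T$. The exponent in $\rho^C$ never depends on $\la,T$. Multiplicative constants may depend on all the exponents chosen.

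\subsection{Metrics with invariant tori}

\begin{proposition}\label{prop:K}
The set $\cK(M)$ is open and nonempty. It contains every flat metric on $\T^n$, and its closure contains every Zoll metric.
\end{proposition}

\begin{proof}
By the isoenergetic KAM theorem for smooth Hamiltonians (see \cite{Pos}), a Diophantine torus satisfying $({\bf K1})$ persists under small perturbations and moves little in any $C^k$ norm. Both conditions are then preserved. For a flat metric we take $\Lambda=\{\eta={\rm const}\}$.

Any $M$ contains an open set $\T^{n-1}\times(-1,1)$. Choose a metric with $p=\eta_n^2+(1+x_n^2)|\eta'|^2$ near $x_n=0$. If $I$ is the action of the oscillator, then $p=|\eta'|^2+2|\eta'|I$. This function is homogeneous of degree two and has invertible Hessian. Hence $\langle A^{-1}\alpha,\alpha\rangle=2$, which gives $({\bf K1})$. For small $I$ the two sheets of the torus are almost parallel, which gives $({\bf K2})$.

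For a Zoll metric, the linearized Poincar\'e map of a geodesic is the identity. Keep this geodesic, and increase the curvature operator along a short simple arc of it by $\delta$ times a nonnegative bump. The map becomes $\exp(\delta\mathbb JS+O(\delta^2))$, where $\mathbb J$ is the symplectic matrix and $S$ is definite. So it is stably elliptic. By \cite{KT}, a further small perturbation makes it non-resonant up to order four with invertible twist. The KAM theorem then gives Diophantine tori satisfying $({\bf K1})$ arbitrarily close to the geodesic. Near a simple point of the geodesic their sheets are almost parallel. Regular values exist there by Sard's theorem, because a Lagrangian plane transported along a geodesic meets the vertical only at isolated times.
\end{proof}

From now on we fix $g\in\cK(M)$ and a small ball $\mathfrak B$ around the regular value. Over $\mathfrak B$, the torus $\{\xi={\rm const}\}$ is a finite union of graphs $d_xS_a(x,\xi)$, which we call sheets. The angle on the sheet $a$ is $\theta_a=\pa_\xi S_a$. Put $\eta_a=d_xS_a(x,0)$.

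No two of the $\eta_a$ are opposite. Otherwise $\Lambda=-\Lambda$ by minimality. The map $\eta\mapsto-\eta$ reverses the flow, so it would act on $\Lambda$ as $\theta\mapsto{\rm const}-\theta$ and would have a fixed point, which is absurd. Hence, for some $c_0\in(0,1)$,
\begin{equation}\label{angles}
c_0\le|\langle\eta_1,\eta_a\rangle|\le1-c_0\quad\text{on }\mathfrak B,\qquad a\ne1.
\end{equation}

\subsection{Quasimodes}
The next statement collects standard semiclassical facts.

\begin{proposition}\label{prop:qm}
Let $\la\ge\rho^{100}$, and let $\xi^0=O(1/N)$ satisfy $p_0(\xi^0)=1$. There are $\xi^*=\xi^0+O(1/\la)$, functions $\psi_m$ and real numbers $E_m$, for $m\in\Z^n$ with $|m|\le2\rho$, such that the following holds up to negligible errors. Here $1\le\rho'\le\rho/N$.

$(i)$ The $\psi_m$ are orthonormal and $\Delta_g\psi_m=E_m\psi_m$. We have $E_0=\la^2+O(\la)$ and, for a vector $\mathsf b=O(1)$,
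\[
E_m=E_0+(\la\nabla p_0(\xi^0)+\mathsf b)\cdot m+\tfrac12\langle p_0''(\xi^0)m,m\rangle+O(\rho^3/\la).
\]

$(ii)$ Let $b\in\cS(\rho')$, and let $B$ be either multiplication by $b$ or $-\la^{-2}\Div(b\nabla\,\cdot)$. For $|m|\le\rho$ we have $B\psi_m=\sum B_{m'm}\psi_{m'}$, where
\[
B_{m'm}=O\big(\langle(m-m')/\rho'\rangle^{-\infty}\big),\qquad B_{m'm}=\hat b(m'-m)+O(\rho^2/\la).
\]
Here $\hat b$ denotes the Fourier coefficients of $\theta\mapsto b(x(\theta,\xi^*))$.

$(iii)$ On $\mathfrak B$ we have $\psi_m=\sum_ae^{\ii\la S_a(x,\xi^*)}b_{a,m}$ with $b_{a,m}\in\cS(\langle m\rangle)$. Moreover $b_{1,m}=b_*e^{\ii m\cdot\theta_1(x,\xi^*)}+O(\rho^2/\la)$, where $b_*\in\cS(1)$ and $|b_*|\asymp1$.

$(iv)$ If $b\in\cS(\rho')$ is supported in a fixed compact subset of $\mathfrak B$, then $be^{\ii\la S_1(x,\xi^*)}=\sum c_m\psi_m$ with $c_m=O(\langle m/\rho'\rangle^{-\infty})$.
\end{proposition}

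\begin{proof}
Put $h=1/\la$. We use the quantum Birkhoff normal form at a Diophantine torus (\cite{CdV}; see also \cite{Pop}, \cite[Sections 2--3]{HSV} and \cite[Theorem 1.1]{DR}). It provides a Fourier integral operator that quantizes the Birkhoff coordinates and is microlocally unitary near $\Lambda$. This operator acts on Floquet periodic functions of $\theta$. It conjugates $h^2\Delta_g$ to a real multiplier $(p_0+hp_1+\cdots)(hD_\theta)$, modulo a symbol $O((|\xi|+h)^\infty)$.

Let $\xi^*/h$ be the point of the Floquet lattice closest to $\xi^0/h$, and let $\psi_m$ be the normalized image of $e^{\ii(\xi^*/h+m)\cdot\theta}$. The remainder is negligible on these modes, and Taylor's formula gives $(i)$. Item $(ii)$ is Egorov's theorem for symbols that lose $h^{-\delta}$ per derivative, with $\delta<1/2$ (see \cite[Section 3]{DG}). Items $(iii)$ and $(iv)$ follow from the local form of the operator, whose phase on the sheet $a$ is $S_a(x,\xi)-\theta\cdot\xi$, by stationary phase.
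\end{proof}

\section{A finite dimensional pump}\label{sec:pump}

Fix a compact box $\cO\subset\R^d$ on which $\om_3>0$, and assume $Q\ge N^8$. Write $\om=(\om',\om'')\in\R^3\times\R^{d-3}$. By Dirichlet's theorem we can choose, measurably in $\om'$, a primitive vector $\Omega=(p_1,p_2,q)\in\Z^3$ with $1\le q\le Q$ such that
\begin{equation}\label{dirichlet}
\om'=c\,\Omega+\delta,\qquad c=\om_3/q,\qquad|\delta|\lesssim Q^{-1/2}/q.
\end{equation}
Fix an integer $C_0$, depending only on $\cO$, with $C_0\ge1+(|p_1|+|p_2|)/q$. Put $(s_1,s_2,s_3)=(2C_0+1)(0,1,3)$.

For $\psi\in\T^2$ define
\[
\mathbf n(\psi)=(\sin\psi_1,\sin\psi_2,1+\cos\psi_1+\cos\psi_2),\qquad\mathsf h(\psi)z=\ii\,\mathbf n(\psi)\times z\quad(z\in\C^3).
\]
We have $1\le|\mathbf n|\le3$. The south pole has a single, regular preimage under $\mathbf n/|\mathbf n|$, so this map has degree $\pm1$. The Hermitian matrix $\mathsf h$ has zero diagonal and eigenvalues $0,\pm|\mathbf n|$. Its positive eigenline is the pull-back of $T\mathbb S^2$ or of its conjugate, so it has Chern number $\pm2$. We define the real trigonometric polynomial
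\[
f(\vp)=\sum_{a\ne b}\mathsf h_{ab}(\vp_1,\vp_2)\sum_{|k|\le C_0}e^{\ii(s_b-s_a+k)\vp_3}.
\]
Let $\mathsf S_q=\{s_aq+m:1\le a\le3,\ 0\le m<q\}$. On $\C^{\mathsf S_q}$ put $\mathsf J={\rm diag}(j)$ and $\mathbf 1=(1,\dots,1)^T$. We consider Hermitian matrices
\begin{equation}\label{pump}
H(\vp)=c\,\mathsf J+\mu f(\vp)\mathbf 1\mathbf 1^T+\mathsf R(\vp),\qquad|\mu|\asymp Q^{-1/4}/q,\quad\mathsf R\in Q^{-3}\cS(1).
\end{equation}

\begin{theorem}[Resonance at every energy]\label{thm:pump}
There are sets $\cO_N\subset\cO$ with $\meas(\cO\setminus\cO_N)\to0$ such that the following holds for $\om\in\cO_N$ and $T\ge N^C$. Let $H$ be as in \eqref{pump}, let $e$ be a moderate real function on $\T^d$, and let $U(t)$ be the propagator of $(H+e)(\om t)$. Then there are a moderate $F:\T^d\to\C^{\mathsf S_q}$ and $t\in[0,T]$ such that
\[
\Big|\int_0^tU(s)^*F(\om s)\,ds\Big|\ge N^{-C}\sqrt T.
\]
\end{theorem}

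We define $\cO_N$ by the conditions
\begin{align}
|\om\cdot l|&\ge N^{-1}|l|^{-d},&&0\ne l\in\Z^d,\label{d1}\\
|\om'\cdot l|&\ge Q^{-5}|l|^{-1},&&l\in\Z^3\cap\Omega^\perp,\ 0<|l|\le e^N,\label{d2}\\
\dist(\om''\cdot l,c\Z)&\ge cQ^{-1/20},&&l\in\Z^{d-3},\ 0<|l|\le Q^{1/(40d)}.\label{d3}
\end{align}
Condition \eqref{d1} removes a measure $O(1/N)$. There are $O(Q^3)$ possible vectors $\Omega$, and for each of them $\sum|l|^{-2}\lesssim N$ over the range of \eqref{d2}. So \eqref{d2} removes a measure $O(NQ^{-2})$. For fixed $\om'$, condition \eqref{d3} removes a measure $O(Q^{-1/40})$.

By \eqref{d1}, $e$ is a constant plus $\om\cdot\pa_\vp$ of a moderate real function. The second term produces a phase that can be absorbed in $F$. So we assume that $e$ is constant.

\subsection{An almost invariant bundle}
Embed $\mathbb F=\T\times\T^{d-3}$ in $\T^d$ by $\iota(\tau,y)=(\Omega\tau,y)$. On $L^2(\mathbb F;\C^{\mathsf S_q})$, with normalized measure, let $\mathbf H(\vp)$ be multiplication by $H(\vp+\iota(\cdot))$. A family of operators is \emph{covariant} if replacing $\vp$ by $\vp+\iota(\varsigma)$ conjugates it by the translation by $\varsigma$. Its commutators with $\pa_\tau$ and $\pa_y$ are then its derivatives $\Omega\cdot\pa_{\vp'}$ and $\pa_{\vp''}$.

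\begin{lemma}\label{lem:bundle}
There is a covariant orthogonal projection $P(\vp)$ of rank $q$ such that:

$(i)$ $\om\cdot\pa_\vp P+\ii[\mathbf H,P]$ is negligible;

$(ii)$ the operators $\pa_\tau^k\pa_y^\beta\circ(\pa_\vp^{\beta'}P)$ have norm $O(Q^k)$;

$(iii)$ $\Ran P$ has nonzero Chern number over the torus of $(\vp_1,\vp_2)$;

$(iv)$ $|v(0)|\ge\frac12\|v\|$ for every $v\in\Ran P(\vp)$.
\end{lemma}

\begin{proof}
Put $\mathsf d(l)=\om''\cdot l$ for $|l|\le Q^{1/(40d)}$, and $\mathsf d(l)=c/2$ otherwise. Define
\[
K(\vp)=cD_\tau+\mathsf d(D_y)+\mathbf H(\vp),\qquad K_0=cD_\tau+\mathsf d(D_y)+c\,\mathsf J.
\]
Then $K=K_0+\mu\Gamma^*f\Gamma+\mathsf R$, where $\Gamma v=\sum_jv_j$. By \eqref{d3}, the kernel of $K_0$ has the basis $e^{-\ii j\tau}\mathbf e_j$, $j\in\mathsf S_q$, and the rest of the spectrum is at distance at least $cQ^{-1/20}$ from $0$.

Let $\mathbf h(\vp)$ be the compression of $\Gamma^*f\Gamma$ to this kernel. Its entry $(j,j')$ is $\sum_{\Omega\cdot l=j'-j}\hat f(l)e^{\ii l\cdot\vp'}$. Take $\vp=(\psi,0)$, $j=s_aq+m$ and $j'=s_bq+m'$. The constraint says that $p_1l_1+p_2l_2\equiv m'-m$ modulo $q$. It then determines $l_3$, and $|l_3-s_b+s_a|\le C_0$. By the choice of the $s_a$, only $\mathsf h_{ab}$ contributes. A discrete Fourier transform in $m$ therefore turns $\mathbf h$ into
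\[
\bigoplus_{k\in\Z/q\Z}\mathsf h\big(\psi+2\pi k(p_1,p_2)/q\big).
\]
By covariance, the spectrum of $\mathbf h(\vp)$ lies in $\{0\}\cup\pm[1,3]$ for every $\vp$. Its positive spectral projection $P_{\mathbf h}$ has rank $q$ and Chern number $\pm2q$.

Let $G=(|K_0|+|\mu|)^{-1/2}$, and let $\Pi^\perp$ be the projection on $(\ker K_0)^\perp$. The operator $\Gamma G^2\Gamma^*$ is the Fourier multiplier $\sum_{j\in\mathsf S_q}(|c(k+j)+\mathsf d(l)|+|\mu|)^{-1}$. Hence
\[
\|\Gamma G\Pi^\perp\|^2\lesssim(Q^{1/20}+\log Q)/c\lesssim Q^{-1/5}/|\mu|,\qquad\|\Gamma G\|^2\lesssim1/|\mu|.
\]
On the circle $|\zeta-2\mu|=\frac32|\mu|$ we obtain
\[
G(K-\zeta)G=\frac{\mu\mathbf h-\zeta}{|\mu|}\oplus{\rm sign}\,K_0+O(Q^{-1/10}),
\]
and all $\vp$-derivatives of this operator are bounded. So $\|\pa_\vp^\beta(K-\zeta)^{-1}\|\lesssim1/|\mu|$, and the Riesz projection of the circle is $P_{\mathbf h}+O(Q^{-1/10})$.

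Since $|\delta|/|\mu|\lesssim Q^{-1/4}$, Lemma \ref{lem:adiab} gives a covariant projection $P=P_{\mathbf h}+O(Q^{-1/10})$ with bounded derivatives. It satisfies $\|KP\|\lesssim|\mu|$, and $\delta\cdot\pa_{\vp'}P+\ii[K,P]$ is negligible. Closeness to $P_{\mathbf h}$ gives $(iii)$.

Item $(ii)$ follows from covariance and the identity $P=(1-P+P_{\mathbf h})^{-1}P_{\mathbf h}P$. Indeed, functions in $\Ran P_{\mathbf h}$ are independent of $y$ and have $\tau$-frequencies $O(Q)$. By $(ii)$, we may replace $\mathsf d(D_y)$ by $\om''\cdot D_y$ in $[K,P]$ with a negligible error. Covariance and \eqref{dirichlet} then give $(i)$.

For $(iv)$, suppose first that $\mathsf R=0$, and call the projection $P^0$. It commutes with $\pa_y$ and is close to $P_{\mathbf h}$, so its range consists of functions of $\tau$ alone. A unit vector $v$ in it satisfies $c\,\pa_\tau|v|^2=2{\rm Re}\langle\ii Kv,v\rangle_{\C^{\mathsf S_q}}$. Thus $|v(\tau)|^2=1+O(|\mu|/c)=1+o(1)$.

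In general, repeat the construction with $Q^{3/2}\sin(s)\mathsf R$ in place of $\mathsf R$, treating $s$ as an extra angle. All the estimates above remain true, so $\|P-P^0\|\lesssim Q^{-3/2}$. By $(ii)$, interpolation and the Sobolev embedding, $P-P^0$ is $o(1)$ from $L^2$ to $L^\infty$. This proves $(iv)$.
\end{proof}

\subsection{Cocycles of nonzero degree}
For $A:\T\to U(q)$ and $\vartheta\in\R$, put $x_k=x+2\pi k\vartheta$ and $A_k(x)=A(x_{k-1})\cdots A(x_0)$. For $\mathsf e:\T\to\C^q$ put $S_k(x)=\sum_{i<k}A_i(x)^*\mathsf e(x_i)$.

\begin{lemma}\label{lem:flux}
Suppose that $A$ is moderate, that $\deg\det A\ne0$, and that $\dist(k\vartheta,\Z)\ge N^{-C}/k$ for $1\le k\le e^{\sqrt N}$. Let $m\ge1$ be an integer bounded by a fixed power of $N$. Then there are a moderate $\mathsf e$ and $k\le N^Cm$ with $|S_k(0)|\ge N^{-C}\sqrt m$. The exponents do not depend on $m$.
\end{lemma}

\begin{proof}
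Define a unitary operator on $L^2(\T;\C^q)$ by $(\cU v)(x_1)=A(x)v(x)$. Let $\Pi$ be the projection on nonnegative frequencies, and put
\[
\mathcal F=\cU^*\Pi\cU-\Pi=A^*[\Pi,A].
\]
In the Fourier basis, the moduli of the entries of $\mathcal F$ have sum at most $N^C$. The contribution of the frequencies larger than $N^C$ is negligible. A direct computation gives
\[
\Tr\mathcal F=\frac1{2\pi\ii}\int_\T\Tr(A^*A')=\deg\det A.
\]
For $k\ge1$, cyclicity gives $k\Tr(\cU^k\mathcal F)=\Tr[\Pi,\cU^k]$. This is zero, since the commutator has zero diagonal. The case $k\le-1$ follows by taking adjoints. Hence $\mathcal Y=\sum_{i<m}\cU^{-i}$ satisfies
\[
\Tr(\mathcal Y^*\mathcal Y\mathcal F)=m\deg\det A.
\]
It follows that $\|\mathcal Y\mathsf e\|^2\ge N^{-C}m$ for some Fourier basis vector $\mathsf e$ of frequency at most $N^C$. Note that $\mathcal Y\mathsf e=S_m$.

We have $\|\pa^jS_m\|_\infty\le C_j(N^Cm)^{j+1}$. The Landau--Kolmogorov inequality with $j$ large gives $\|S_m'\|_\infty\le N^Cm\|S_m\|_\infty$. Therefore $|S_m|\ge N^{-C}\sqrt m$ on an interval of length $1/(N^Cm)$.

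By Dirichlet's theorem and the hypothesis on $\vartheta$, the first $k$ points of the orbit of $0$ are $N^C/k$-dense. So some $2\pi k\vartheta$ with $k\le N^Cm$ lies in this interval. Since $S_{k+m}(0)-S_k(0)=A_k(0)^*S_m(2\pi k\vartheta)$, one of $k$ and $k+m$ has the required property.
\end{proof}

\subsection{Proof of Theorem \ref{thm:pump}}
Choose a basis $l_1,l_2$ of $\Z^3\cap\Omega^\perp$ of size at most $N^C$. The angles $z_i=l_i\cdot\vp'$ identify $\T^d/\iota(\mathbb F)$ with $\T^2$. The flow projects to the linear flow with frequencies $\delta_i'=\om'\cdot l_i$.

Regard the elements of $\Ran P(\vp)$ as functions on the coset $\vp+\iota(\mathbb F)$. By covariance they form a space $\mathcal V_z$ that depends only on $z$. The map $(\vp_1,\vp_2)\mapsto z$ is a finite covering, so the bundle $\mathcal V$ has nonzero Chern number. Let $\mathbf U(t)$ transport functions from the coset $z$ to the coset $z+\delta't$, by solving $\ii\dot v=(H+e)v$ along each orbit. By Lemma \ref{lem:bundle}$(i)$ it maps $\mathcal V_z$ to $\mathcal V_{z+\delta't}$, up to a negligible error.

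By \eqref{d2}, the return time to the circle $\{z_2=0\}$ is $T_0=2\pi/|\delta_2'|\le N^C$, and the rotation number $\vartheta=\delta_1'/|\delta_2'|$ satisfies the hypothesis of Lemma \ref{lem:flux}. Choose a moderate orthonormal frame $\Xi(x)$ of $\mathcal V$ on this circle, by parallel transport corrected with a logarithm of the holonomy. Up to a negligible error,
\[
\mathbf U(T_0)\Xi(x)=\Xi(x+2\pi\vartheta)A(x),
\]
with $A$ unitary and moderate. The matrix $A$ is a clutching function of $\mathcal V$, so $\deg\det A\ne0$.

Let $\mathsf e$ and $k$ be given by Lemma \ref{lem:flux}, with $m=\lfloor N^{-C}T\rfloor$ chosen so that $kT_0\le T$. Let $\beta\in C_c^\infty((0,T_0))$ be moderate, with integral $1$. On the coset $(x,0)+\delta's$, where $0\le s\le T_0$, define $F=\beta(s)\mathbf U(s)\Xi(x)\mathsf e(x)$. This is a moderate function on $\T^d$. Up to a negligible error, $\int_0^{kT_0}U(s)^*F(\om s)\,ds$ is the value at the origin of the function $\Xi(0)S_k(0)$. We conclude by Lemma \ref{lem:bundle}$(iv)$. \qed

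\section{Transfer to high frequencies}\label{sec:transfer}

For an integer $R\ge1$, consider the bound
\begin{equation}\label{bound}
\|u(t)\|_{H^{1/R}}\le R\,\Phi(t)\|u(0)\|_{H^R}\quad\text{for all }t\ge0\text{ and all smooth solutions of \eqref{LS}}.
\end{equation}
This section proves the following result.

\begin{theorem}[Transfer]\label{thm:transfer}
Let $g\in\cK(M)$, with $c_0$ as in \eqref{angles}, and let $V$ be smooth. Let $\mathcal I\subset\R\setminus\{0\}$ be a compact interval. Let $\cO$ be a compact box on which $0<\om^\circ\le\om_3\le(1+c_0/10)\om^\circ$. For any integers $r,R\ge1$ there are smooth pairs $(g_N,V_N)$ and sets $\mathcal A_N\subset\mathcal I\times\cO$ such that:

$(i)$ $(g_N,V_N)\to(g,V)$ in $C^r$;

$(ii)$ the indicator function of $\mathcal A_N$ converges weakly to the constant $c_0/100$;

$(iii)$ for $(\e,\om)\in\mathcal A_N$, the bound \eqref{bound} fails for $(g_N,V_N)$.
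\end{theorem}

Throughout the section $Q=N^{4(r+1)}$.

\subsection{A resonance close to the torus}
Let $\mathsf z_a=d_x\theta_1(x,0)[2\eta_a^\sharp]$. Then $\mathsf z_1=\alpha$, and by \eqref{angles} no other $\mathsf z_a$ is parallel to $\alpha$. After shrinking $\mathfrak B$, we can choose a unit vector $\nu^0\in\alpha^\perp$ such that $\langle A\nu^0,\nu^0\rangle\ne0$ and $|\nu^0\cdot\mathsf z_a|\asymp1$ on $\mathfrak B$ for $a\ne1$.

Round large multiples of $\nu^0$ to integer vectors and divide by the greatest common divisor. This gives primitive vectors $\nu$ with $\nu/|\nu|\to\nu^0$ and $|\nu\cdot\alpha|\lesssim1$. Their length tends to infinity because $\alpha$ is non-resonant. We set $N=|\nu|$.

The projection on $\nu^\perp$ of any $k\in\Z^n\setminus\Z\nu$ has length at least $1/N$. A measure estimate in a ball of radius $1/N$ of $\nu^\perp$ gives $\alpha'=\alpha+O(1/N)$ with
\begin{equation}\label{res}
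\alpha'\cdot\nu=0,\qquad|\alpha'\cdot k|\ge N^{-3}|k|^{-n-1}\quad(k\in\Z^n\setminus\Z\nu).
\end{equation}
By $({\bf K1})$ there is $\xi^0=O(1/N)$ such that $p_0(\xi^0)=1$ and $\nabla p_0(\xi^0)$ is parallel to $\alpha'$. Put $\mathfrak a=\frac12\langle p_0''(\xi^0)\nu,\nu\rangle$, so that $|\mathfrak a|\asymp N^2$.

We apply Proposition \ref{prop:qm} twice. The \emph{high} modes correspond to $\la_+=\la$ and this $\xi^0$. The \emph{low} modes correspond to $\la_-=\la^{1/(4R^2)}$ and $\xi^0=0$. The associated objects carry a superscript $\pm$. We abbreviate $S_a^\pm=S_a(\cdot,\xi^{*\pm})$ and $\mathsf y(x)=\nu\cdot\theta_1(x,\xi^{*+})$. Let $\chi\ge0$ be a fixed bump supported in $\mathfrak B$, rescaled so that $(2\pi)^{-n}\int\chi\,d\theta_1=1$ on the first high sheet.

\begin{lemma}\label{lem:aver}
Let $v$ be moderate on $\T$, and let $b=\chi\,v(\mathsf y)$. On the high torus, $\hat b(j\nu)-\hat v(j)$ is negligible for $j\ne0$.
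\end{lemma}

\begin{proof}
Expand $v$ in a Fourier series. The first sheet contributes $\hat v(j)$, plus terms containing a Fourier coefficient of $\chi$ at a nonzero multiple of $\nu$. These terms are negligible. For the same reason, the mean of $v$ gives a negligible contribution on the other sheets.

For a harmonic $j'\ne0$ on a sheet $a\ne1$, the phase is $j'\mathsf y-j\nu\cdot\theta$. Its derivative along $\alpha'$ is $j'N(\nu^0\cdot\mathsf z_a+o(1))$, and its higher derivatives along $\alpha'$ are $O(|j'|N)$. We integrate by parts in this direction.
\end{proof}

\subsection{Inserting the ladders}
Fix a nonzero $\mathsf v\ge0$ in $C_c^\infty((0,1))$, regarded as a function on $\T$. The next lemma is proved in Appendix \ref{app:wells}.

\begin{lemma}\label{lem:wells}
Let $\Sigma_1,\Sigma_2,\ldots\subset[-1,1]$ be at most $Q^5$ nonempty sets, each $Q^{-2}$-separated, with at most $Q^6$ points in total. There are a moderate real function $\mathsf V$ on $\T$ and numbers $0<\mathsf E_i\le Q^{53}$ such that the following holds for $|j_0|\le1$.

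The spectrum of $(D_y+j_0)^2+\mathsf V$ within distance $Q^{10}$ of $\mathsf E_i$ consists of $\#\Sigma_i$ simple eigenvalues. They are the points of $\mathsf E_i+\Sigma_i$, up to negligible errors. Their normalized eigenfunctions can be chosen so that any two of them, equal or not, satisfy
\[
\langle\mathsf vu,u'\rangle=\mathsf w_i+O(Q^{-8}),\qquad\mathsf w_i\asymp1/\#\Sigma_i.
\]
\end{lemma}

We apply the lemma to the sets $\frac{\varpi}{\mathfrak aq}\mathsf S_q$, where $1\le q\le Q$ and $\varpi$ runs over a $Q^{-3}$-net of the range of $\om_3$. We then put
\[
w=\la^{-2}\mathfrak a\,\chi\,\mathsf V(\mathsf y),\qquad g_N=(1+w)^{-1}g,\qquad V^{(1)}=Q^{-1/4}f(\vp)\,\chi\,\mathsf v(\mathsf y).
\]
We have $\|V^{(1)}\|_{C^r}\lesssim1/N$. If $\la$ is a large enough power of $N$, then $w\to0$ in $C^{r+R}$.

Multiplication by $\mathfrak d=(1+w)^{-n/4}$ is unitary from $L^2(g_N)$ to $L^2(g)$, and it changes the norms in \eqref{bound} by bounded factors. It conjugates $\Delta_{g_N}+\e(V+V^{(1)})$ to
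\[
\mathcal H(\vp)=\Delta_g-\Div(w\nabla\,\cdot)+\mathfrak d^{-1}\Div((1+w)\nabla\mathfrak d)+\e(V+V^{(1)}).
\]
Let $H^\pm(\vp)$ be the Hermitian matrix of $\mathcal H$ on the modes $\psi_m^\pm$, $|m|\le\rho$. It does not depend on $\om$. By Proposition \ref{prop:qm}, for a suitable $\rho_0=N^C$,
\[
H^\pm={\rm diag}(E_m^\pm)+Y^\pm,\qquad\pa_\vp^\beta Y^\pm_{mm'}=O\big(\rho_0\langle(m-m')/\rho_0\rangle^{-\infty}\big),
\]
up to negligible terms. Let $U^\pm(t,s)$ be the propagator of $H^\pm(\om t)$, and write $U^\pm(t)=U^\pm(t,0)$. We say that a vector \emph{has radius} $\mathsf r$ if its components with $|m|>\mathsf r$ are negligible.

\begin{lemma}\label{lem:nf}
$(i)$ Let $\rho_0^{n+2}\le\mathsf r\le\rho/N^3$ and $|t|,|s|\lesssim T$. Then $U^\pm(t,s)$ maps polynomially bounded vectors of radius $\mathsf r$ to vectors of radius $N^2\mathsf r$.

$(ii)$ There are a unit vector $\mathfrak s(\vp)$ of radius $N\rho_0$ and a real function $e^-(\vp)$ such that $(-\ii\om\cdot\pa_\vp+H^--e^-)\mathfrak s$ is negligible. The function $e^--E_0^-$ is moderate. The vector $\mathfrak s-\mathbf e_0$ and its derivatives are $O(1/N)$ in $\ell^1$.
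\end{lemma}

\begin{proof}
Use the algebra norms $\sum_l\langle l/\rho_0\rangle^k\sup_{m-m'=l}|Y_{mm'}|$. In these norms $Y^\pm$ and its derivatives are $O(\rho_0^{n+1})$. Put $\Gamma=\rho_0^{n+2}$.

Conjugate $-\ii\om\cdot\pa_\vp+H^\pm$ by $e^X$, where $X_{mm'}=Y_{mm'}/(E_{m'}-E_m)$ if $|E_m-E_{m'}|>\Gamma$, and $X_{mm'}=0$ otherwise. This removes the corresponding entries and creates a remainder smaller by a factor $O(1/\rho_0)$. Iterating, we get a unitary $1+O(1/\rho_0)$ that leaves only entries with $|E_m-E_{m'}|\le\Gamma$, up to a negligible error. This unitary enlarges radii by at most $N\rho_0$.

For the low modes, distinct $E_m$ differ by at least $\la_-\rho^{-C}$. So the resulting matrix is diagonal, which gives $(ii)$ and the low case of $(i)$.

For the high modes, \eqref{res} shows that distinct lines $m+\Z\nu$ are separated in energy by at least $\la\rho^{-C}$. If $|m|\le2\mathsf r$, then
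\[
E_{m+j\nu}=\mathfrak a(j-j_m)^2+{\rm const}+O(1),\qquad|j_m|\lesssim\mathsf r.
\]
These energies have a gap larger than $\Gamma$ at some level $|j-j_m|\asymp\mathsf r$ beyond $|j_m|$. So the block containing $m$ lies in a ball of radius $O(N\mathsf r)$.
\end{proof}

\begin{lemma}\label{lem:ladder}
For $(\e,\om)\in\mathcal I\times\cO$ there are isometries $\Xi(\vp)$ from $\C^{\mathsf S_q}$ into the high modes such that, up to a negligible error,
\[
(-\ii\om\cdot\pa_\vp+H^+)\Xi=\Xi\,(H+e^+).
\]
Here $H$ has the form \eqref{pump}, and $e^+-E_0^+$ is a moderate real function. Moreover $\Xi-\Xi_0\in Q^{-10}\cS(1)$, where the columns of $\Xi_0$ are the Fourier coefficients of eigenfunctions $u_j$, $j\in\mathsf S_q$, from Lemma \ref{lem:wells}, placed on the line $\Z\nu$.
\end{lemma}

\begin{proof}
Identify the mode $j\nu$ with $e^{\ii jy}$. By Proposition \ref{prop:qm} and Lemma \ref{lem:aver}, the block of $H^+$ on $\Z\nu$ is the truncation to $|j|\le\rho/N$ of
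\begin{equation}\label{line}
\mathfrak a\big[(D_y+j_0)^2+\mathsf V\big]+\e Q^{-1/4}f(\vp)\,\mathsf v+E_0^++(\text{a moderate real function of }\vp),
\end{equation}
up to $O(\rho^C/\la)$ with all $\vp$-derivatives. Here $j_0=O(1/N)$. Select the set $\Sigma_i$ with the $q$ of \eqref{dirichlet} and with $|\varpi-\om_3|\le Q^{-3}$.

Consider first $\e=0$. The modes off the line are at distance at least $\la\rho^{-C}$ from the selected eigenvalues. The modes of \eqref{line} removed by the truncation are at distance $\gtrsim\rho^2$. All couplings to these modes have norm at most $N^C$. By the Schur complement formula, the selected eigenvalues and eigenvectors of \eqref{line} approximate those of $H^+$ to within $O(Q^{-20})$, if $\rho$ and $\la$ are large enough. These eigenvalues lie in an interval of bounded length, and the rest of the spectrum is at distance at least $Q^{10}$.

The part of $H^+$ that contains $\e$ is bounded, with all its $\vp$-derivatives. Lemma \ref{lem:adiab}, with $\delta=\om$, gives an almost invariant projection $P\in\Xi_0\Xi_0^*+Q^{-10}\cS(1)$. Put $\Xi=P\Xi_0(\Xi_0^*P\Xi_0)^{-1/2}$. The intertwining relation then holds with the Hermitian matrix $\Xi^*(-\ii\om\cdot\pa_\vp+H^+)\Xi$.

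Subtract a selected eigenvalue $E$ from both sides and multiply on the left by $\Xi_0^*$. Since $\Xi_0^*(H^+-E)$ is bounded, this matrix lies in $\Xi_0^*H^+\Xi_0+Q^{-10}\cS(1)$. Now \eqref{line} and Lemma \ref{lem:wells} give \eqref{pump}, with $\mu=\e Q^{-1/4}\mathsf w_i$.
\end{proof}

\subsection{The coupling}
Put $M_0=\rho_1\lceil10\la\la_-/(\om^\circ\rho_1)\rceil$, and define
\[
\cL=\Big\{M_0k+\ell:\ k\in\Z,\ \Big|\frac{\om^\circ M_0k}{\la^2}-1\Big|\le\frac{c_0}5,\ \ \ell\in\rho_1\Z,\ |\ell|\le\frac{c_0\la\la_-}{10\om^\circ}\Big\}.
\]
Let $D(s)=\sum_{L\in\cL}e^{-\ii Ls}$. This is a product of two Dirichlet kernels, and the sum over $\ell$ has degree less than $M_0$. Hence
\begin{equation}\label{kernel}
\|D\|_{L^1(\T)}\lesssim\log^2\la,\qquad\|D\|_{L^2(\T)}\lesssim\la.
\end{equation}
Let $\mathcal A_N^0$ be the set of $(\e,\om)\in\mathcal I\times\cO_N$ such that
\[
\dist(\la^2/\om_3,M_0\Z)\le c_0\la\la_-/(20\om^\circ).
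\]
Since $\la^2/M_0\to\infty$, its indicator function converges weakly to $c_0/100$. On this set, every $L\in\cL$ satisfies
\begin{equation}\label{detune}
|\om_3L-\la^2|\le\tfrac12c_0\la^2,\qquad|\om_3L-\la^2|\notin\big(\tfrac15c_0\la\la_-,\,9\la\la_-\big).
\end{equation}

Let $\zeta(\vp,y)=\sum_{|l|,|j|\le2\rho_1}\zeta_{l,j}e^{\ii l\cdot\vp+\ii jy}$, with coefficients $|\zeta_{l,j}|\le1$ to be chosen. Put $\Psi_0=\la S_1^+-\la_-S_1^-$ and
\[
W=2{\rm Re}\Big(D(\vp_3)\,e^{\ii\Psi_0}\,\chi\,\frac{b_*^+}{b_*^-}\,\zeta(\vp,\mathsf y)\Big),\qquad V_N=V+V^{(1)}+\kappa W,\qquad\kappa=\la^{-2r-4}.
\]
Then $\kappa W\to0$ in $C^r$. The remaining parameters are fixed by
\[
\kappa\sqrt T=\sigma_0:=\la^{-1/(4R)},\qquad J=8R(2r+6),\qquad\rho=\rho_1N^{3J+7}.
\]
We take $\la$ so large that $\la_-$ and $\sigma_0^{-1}$ exceed all the powers $\rho^C$ that occur.

By Proposition \ref{prop:qm}$(iii)$, for $\varsigma\in\{+,-\}$ the function $W\psi_m^\varsigma$ is a sum of terms
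\begin{equation}\label{terms}
e^{\mp\ii L\vp_3}e^{\ii\Psi}b(\vp,x),\qquad\Psi=\pm\Psi_0+\la_\varsigma S_a^\varsigma,\qquad b\in\rho^C\cS(\rho),
\end{equation}
supported in ${\rm supp}\,\chi$. We call a term \emph{resonant} if $\Psi=\la_{-\varsigma}S_1^{-\varsigma}$. This means that $a=1$, with the upper sign for low modes and the lower sign for high modes.

Let $W^\flat$ be the matrix of the scalar products of the resonant terms with the modes of the other family. It is off-diagonal with respect to $H^\flat=H^-\oplus H^+$. Its Hilbert--Schmidt norm is at most $\rho^C|D(\vp_3)|$. By Proposition \ref{prop:qm}$(iv)$, it maps radius $\mathsf r$ to radius $N\mathsf r$ for $N\rho_1\le\mathsf r\le\rho/N^3$.

\subsection{The Dyson series}
Put $U^\flat=U^-\oplus U^+$ and $B(t)=\e\kappa\,U^\flat(t)^*W^\flat(\om t)U^\flat(t)$. Define $\mathcal D_0=1$ and $\mathcal D_j(t)=-\ii\int_0^tB\,\mathcal D_{j-1}$.

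\begin{lemma}\label{lem:upper}
For any choice of $\zeta$, and for $(\e,\om)$ outside a set of measure $o(1)$,
\[
\|\mathcal D_j(t)\|\le(\rho^C\sigma_0)^j\qquad\text{for all }j\ge1,\quad0\le t\le T/\om_3.
\]
\end{lemma}

\begin{proof}
Fix $\e$ and the direction $\om/\om_3$, and use $s=\om_3t$ as time. The operator $Z\mapsto H^+Z-ZH^-$ is at least $\la^2/2$ for the Hilbert--Schmidt product. Apply Lemma \ref{lem:kato} to it, with parameter $1/\om_3$. This bounds one block of $\int_IB$, and the other block is handled by taking adjoints.

By \eqref{kernel}, for any partition of $0\le s\le T$ into intervals $I$,
\[
\int\sum_I\Big\|\int_IB\Big\|^2d\om_3\le\rho^C\kappa^2\la^{-2}\int_0^T|D|^2\le\rho^C\sigma_0^2.
\]
If the intervals have length at most $\la^{-2}$, the Cauchy--Schwarz inequality also gives $\sum_I(\int_I\|B\|)^2\le\rho^C\sigma_0^2$. There are $O(\log N)$ dyadic partitions down to this length. We conclude by Chebyshev's inequality and Lemma \ref{lem:dyadic}.
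\end{proof}

\begin{lemma}\label{lem:lower}
The coefficients $\zeta_{l,j}$ can be chosen so that the following holds for all $(\e,\om)\in\mathcal A_N^0$ outside a set of measure $o(1)$. There is $t\le T/\om_3$ with $|\mathcal D_1(t)\mathfrak s(0)|\ge\rho^{-C}\sigma_0$.
\end{lemma}

\begin{proof}
Fix $(\e,\om)\in\mathcal A_N^0$. Let $L_*$ be the integer closest to the mean of $(e^+-e^-)/\om_3$. Then $L_*=\la^2/\om_3+O(\la)$, so there is $L_0\in\cL$ with $|L_0-L_*|\le\rho_1$. The function $e=e^+-e^--\om_3L_*$ is moderate. Let $U$ be the propagator of $H+e$.

By Lemmas \ref{lem:nf} and \ref{lem:ladder}, up to a negligible error,
\begin{equation}\label{born}
\Xi(0)^*\mathcal D_1(t)\mathfrak s(0)=-\ii\e\kappa\sum_{L\in\cL}\int_0^te^{-\ii(L-L_*)\om_3s}\,U(s)^*\,\mathcal T(\om s)\zeta(\om s,\cdot)\,ds.
\end{equation}
Here $\mathcal T(\vp)z$ is obtained by applying $\Xi(\vp)^*$ to the high coefficients of
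\[
e^{\ii\la S_1^+}\chi\,\frac{b_*^+}{b_*^-}\Big(\sum_m\mathfrak s_m(\vp)b^-_{1,m}\Big)z(\mathsf y).
\]

We claim that $\mathcal T$ has a moderate right inverse. Since $\|\chi z(\mathsf y)\|_{L^2(M)}\lesssim\|z\|_{L^2(\T)}$, the operator $\mathcal T$ and its derivatives are bounded. Replacing $\Xi$ by $\Xi_0$, and the sum in parentheses by $b_*^-$, changes it by $o(1)$. After this replacement, the coefficient on the mode $j\nu$ is $\hat z(j)\int\chi|b_*^+|^2+O(\rho^C/\la)$ for moderate $z$. So $\mathcal T$, restricted to the span of the $u_j$, is a constant $\asymp1$ times the identity, plus $o(1)$. This proves the claim.

Take $F$ and $t\le T/\om_3$ from Theorem \ref{thm:pump}, and write $F=\mathcal Tz$ with $z$ moderate. If $\rho_1$ is large enough, then $\zeta^\circ=e^{\ii(L_0-L_*)\vp_3}z$ has its spectrum in $|l|,|j|\le2\rho_1$, up to a negligible error. Insert $\zeta^\circ$ in \eqref{born}.

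The integral with $L=L_0$ has modulus at least $N^{-C}\sqrt T$. For the other terms, $|L-L_0|\ge\rho_1$ and $s\mapsto U(s)^*F(\om s)$ is moderate. Repeated integration by parts bounds their sum by $N^C\log\la$. By linearity, some single harmonic $(l,j)$, taken with coefficient $1$, contributes a vector of norm at least $\rho^{-C}\sigma_0$ to $\mathcal D_1(t)\mathfrak s(0)$.

Now choose the $\zeta_{l,j}$ independently and uniformly in the unit disc. Condition on all coefficients except this one. The probability that $|\mathcal D_1(t)\mathfrak s(0)|$ is less than $1/N$ times the norm of that vector is at most $N^{-2}$. Fubini's theorem gives the lemma.
\end{proof}

We fix this $\zeta$. We obtain $\mathcal A_N$ by removing the two exceptional sets from $\mathcal A_N^0$.

\subsection{Proof of Theorem \ref{thm:transfer}}
Only $(iii)$ remains to be proved. Let $\cE$ map a vector of coefficients to the corresponding combination of the $\psi_m^\pm$. Let $\mathcal N$ be the sum of the non-resonant terms of $W\cE$. On vectors of radius $\rho/N^3$ we have, up to negligible errors,
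\begin{equation}\label{closed}
\mathcal H\cE=\cE H^\flat,\qquad W\cE=\cE W^\flat+\mathcal N.
\end{equation}

We first construct $X(\vp)$ with $\|X\|\le\rho^C$ such that, up to a negligible error,
\begin{equation}\label{homol}
-\ii\om\cdot\pa_\vp X+\mathcal HX-XH^\flat=-\mathcal N.
\end{equation}
Consider a term \eqref{terms}, in which $b$ is now a row vector indexed by $m$. The left side of \eqref{homol} acts on its amplitude by $b\mapsto\mathfrak mb+\mathcal Rb$, where
\[
\mathfrak m=|\nabla\Psi|^2\mp\om_3L-\la_\varsigma^2,
\]
and $\mathcal R$ maps $\cS(\rho)$ to $\la\rho^C\cS(\rho)$. Here we used $\|H^\varsigma-\la_\varsigma^2\|\lesssim\la\rho$. With $\gamma_a=\langle\eta_1,\eta_a\rangle$, the four cases are
\[
\begin{array}{ll}
\text{low, upper sign, }a\ne1:&\mathfrak m=\la^2-\om_3L+2\la\la_-(\gamma_a-1+o(1)),\\[2pt]
\text{low, lower sign}:&\mathfrak m=\la^2+\om_3L+o(\la^2),\\[2pt]
\text{high, upper sign}:&\mathfrak m=\la^2-\om_3L+2\la^2(\gamma_a+o(1)),\\[2pt]
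\text{high, lower sign, }a\ne1:&\mathfrak m=\om_3L-\la^2+2\la^2(1-\gamma_a+o(1)).
\end{array}
\]
By \eqref{angles} and \eqref{detune}, we have $|\mathfrak m|\gtrsim\la\la_-+|\om_3L-\la^2|$ in the first case, and $|\mathfrak m|\gtrsim\la^2$ in the others. In all cases $|\pa^\beta\mathfrak m|\lesssim|\mathfrak m|$. In the first case this holds because $|\nabla S_1^+|^2$ equals the constant $p_0(\xi^{*+})=1+O(1/\la)$, up to a negligible function.

So $\mathfrak m+\mathcal R$ can be inverted asymptotically by a Neumann series, each step of which gains $\rho^C/\la_-$. Since $\sum_L\sup|\mathfrak m|^{-1}\lesssim\log\la$, this gives $X$.

Now let $(\e,\om)\in\mathcal A_N$. For $0\le t\le T/\om_3$ put
\[
\mathbf c(t)=U^\flat(t)\sum_{j\le J}\mathcal D_j(t)\mathfrak s(0),\qquad u_{\rm app}(t)=\big(\cE+\e\kappa X(\om t)\big)\mathbf c(t).
\]
By Lemma \ref{lem:upper}, $|\mathbf c|\le2$. By Lemma \ref{lem:nf} and the mapping property of $W^\flat$, the vector $\mathbf c$ has radius $\rho_1N^{3J+3}$. So \eqref{closed} and \eqref{homol} give, up to a negligible error,
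\[
(-\ii\pa_t+\mathcal H+\e\kappa W)u_{\rm app}=\e^2\kappa^2(WX-XW^\flat)\mathbf c+\e\kappa(\cE+\e\kappa X)W^\flat U^\flat\mathcal D_J\mathfrak s(0).
\]
By the $L^1$ bound in \eqref{kernel}, the norm of the right side in $L^1_tL^2_x$ is at most
\[
\rho^C\big(\kappa^2T+\kappa T\sigma_0^{J/2}\big)\le\rho^C\sigma_0^2.
\]
Let $u$ be the exact solution with $u(0)=\cE\mathfrak s(0)$. Unitarity gives $\|u(t)-\cE\mathbf c(t)\|_{L^2}\le\rho^C\sigma_0^2$.

At the time given by Lemma \ref{lem:lower}, the high part of $\mathbf c(t)$ has norm at least $\rho^{-C}\sigma_0$, because the terms $j\ge2$ are $O(\rho^C\sigma_0^2)$. Hence $|\langle u(t),\psi_m^+\rangle|\ge\rho^{-C}\sigma_0$ for some $m$. We also have $\|\psi_m^+\|_{H^{-1/R}}\lesssim\la^{-1/R}$ and $\|u(0)\|_{H^R}\lesssim\la_-^R$. Therefore
\[
\frac{\|u(t)\|_{H^{1/R}}}{\|u(0)\|_{H^R}}\ge\rho^{-C}\la^{1/R}\sigma_0\la_-^{-R}\ge\la^{1/(4R)}.
\]
Since $t$ is bounded by a fixed power of $\la$, we have $\Phi(t)=\la^{o(1)}$. So \eqref{bound} fails for large $N$. \qed

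\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $\mathcal Q$ be a compact box in $\{(\e,\om):\e\om_3\ne0\}$ with rational vertices, and let $R\ge1$ be an integer. Let $\mathcal B_{R,\mathcal Q}(g,V)$ be the set of $(\e,\om)\in\mathcal Q$ for which \eqref{bound} holds.

At a fixed time, a solution with fixed smooth datum depends continuously in $H^1$ on $(g,V,\e,\om)$. So \eqref{bound} is a closed condition. By compactness, any open set that contains $\mathcal B_{R,\mathcal Q}(g,V)$ also contains $\mathcal B_{R,\mathcal Q}(g',V')$ for $(g',V')$ close to $(g,V)$. In particular, $\meas\mathcal B_{R,\mathcal Q}$ is upper semicontinuous on the Baire space $\cK(M)\times C^\infty(\T^d\times M;\R)$. The common continuity points of these countably many functions form a residual set. Let $(g,V)$ belong to it.

Suppose that some $\mathcal B=\mathcal B_{R,\mathcal Q}(g,V)$ has measure $\beta>0$. The change $(\vp,\om)\mapsto(-\vp,-\om)$ reduces us to the case $\om_3>0$. After subdividing $\mathcal Q$, we may assume that it satisfies the hypothesis of Theorem \ref{thm:transfer}. Put $\beta'=c_0\beta/400$. There is $r$ such that every smooth pair $(g',V')$ sufficiently $C^r$-close to $(g,V)$ satisfies
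\[
\meas\mathcal B_{R,\mathcal Q}(g',V')>\beta-\beta',\qquad\meas\big(\mathcal B_{R,\mathcal Q}(g',V')\setminus\mathcal B\big)<\beta'.
\]
Hence $\meas(\mathcal B\setminus\mathcal B_{R,\mathcal Q}(g',V'))<2\beta'$. For the pair $(g_N,V_N)$ of Theorem \ref{thm:transfer}, this difference contains $\mathcal B\cap\mathcal A_N$, whose measure tends to $4\beta'$. This is a contradiction.

So for almost every $(\e,\om)$ the bound \eqref{bound} fails for every $R$. For such parameters and any $s>0$, the maps $u(0)\mapsto u(t)/\Phi(t)$, $t\ge0$, are not equicontinuous from $C^\infty(M)$ to $H^s$. By the Banach--Steinhaus theorem they are unbounded on a residual set of data. We intersect these sets over $s=1,\frac12,\frac13,\dots$ \qed

\appendix
\section{Technical lemmata}

\subsection{Adiabatic projections}
The following lemma is Nenciu's construction \cite{Ne}.

\begin{lemma}\label{lem:adiab}
Let $K(\vp)$ be self-adjoint operators depending on a point of a torus, with $K(\vp)-K(0)$ bounded and smooth. Suppose that $\|\pa^\beta(K-\zeta)^{-1}\|\le C_\beta/\gamma$ on a circle $|\zeta-\zeta_0|=\gamma$ with $\zeta_0\in\R$. Let $P_0$ be the Riesz projection of this circle. Let $\delta$ be a vector with $\epsilon=|\delta|/\gamma\le1/N$. Then there is an orthogonal projection $P$ such that
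\[
P-P_0\in\epsilon\,\cS(1),\qquad\|(K-\zeta_0)P\|\lesssim\gamma,\qquad\delta\cdot\pa P+\ii[K,P]\ \text{is negligible}.
\]
The construction commutes with translations of $\vp$ and with constant unitary conjugations.
\end{lemma}

\begin{proof}
By \cite{Ne}, the relations $\ii[K,P_j]=-\delta\cdot\pa P_{j-1}$ and $P_j=\sum_{i=0}^jP_iP_{j-i}$ have a unique solution. With respect to $P_0$, the off-diagonal blocks of $P_j$ are, up to sign, those of
\[
\frac1{2\pi}\oint(K-\zeta)^{-1}(\delta\cdot\pa P_{j-1})(K-\zeta)^{-1}d\zeta.
\]
The diagonal blocks are, up to sign, those of $\sum_{0<i<j}P_iP_{j-i}$. By induction, $P_j$ and $\gamma^{-1}(K-\zeta_0)P_j$ belong to $\epsilon^j\cS(1)$. We sum the series asymptotically and take the spectral projection of the sum near $1$.
\end{proof}

\subsection{Two estimates for time integrals}
The first estimate is a form of Kato's smoothing inequality \cite{Ka}.

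\begin{lemma}\label{lem:kato}
Let $G(s)\ge\gamma>0$ be continuous Hermitian matrices, and let $U_z$ be the propagator of $zG$. For every bounded interval $I$ and every $F\in L^2(I)$,
\[
\int_\R\Big|\int_IU_z(s)^*F(s)\,ds\Big|^2dz\le\frac{2\pi}\gamma\int_I|F|^2.
\]
\end{lemma}

\begin{proof}
For ${\rm Im}\,z\le0$, let $v$ solve $v'=-\ii zGv+F$ and vanish at the left end of $I$. The function $m(z)=\int_I\langle v,F\rangle$ is bounded and holomorphic. We have
\[
2{\rm Re}\,m=|v(\sup I)|^2+2|{\rm Im}\,z|\int_I\langle Gv,v\rangle.
\]
So on the real axis $2{\rm Re}\,m$ is the integrand on the left of the statement. By Young's inequality, $|m(-\ii y)|\le\|F\|^2/(\gamma y)$. We let $y\to+\infty$ in the Poisson formula for ${\rm Re}\,m$.
\end{proof}

\begin{lemma}\label{lem:dyadic}
Let $B$ be an integrable matrix function on $[0,T]$, and let $\mathcal P_k$ be the partition into $2^k$ equal intervals. Let $k_0\ge1$, and suppose that
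\[
\sum_{I\in\mathcal P_k}\Big\|\int_IB\Big\|^2\le\sigma^2\quad(0\le k\le k_0),\qquad\sum_{I\in\mathcal P_{k_0}}\Big(\int_I\|B\|\Big)^2\le\sigma^2.
\]
Then the iterated integrals of $B$ satisfy $\|\mathcal D_j(t)\|\le2(Ck_0^2\sigma)^j$ for all $t\le T$, with an absolute constant $C$.
\end{lemma}

\begin{proof}
Replacing $B$ by $B\mathbf 1_{[0,t]}$ cuts at most one interval of each partition. So the hypotheses remain true with $(k_0+2)\sigma$ in place of $\sigma$. Next multiply $B$ by a complex number $z$ such that $|z|(k_0+2)\sigma=s:=1/(4k_0+4)$.

Let $Y_I$ be the time-ordered exponential over $I$, and put $r_k=\sum_{I\in\mathcal P_k}\|Y_I-1-\int_IB\|$. Then $r_{k_0}\le s^2$. If $I',I''$ are the two halves of $I$, then
\[
Y_I-1=(Y_{I'}-1)+(Y_{I''}-1)+(Y_{I''}-1)(Y_{I'}-1).
\]
Hence $r_{k-1}\le r_k+s^2+r_k^2$. By induction, $r_k\le(2(k_0-k)+1)s^2\le s$. So $\|Y_{[0,T]}\|\le2$, and Cauchy's estimates in $z$ give the result.
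\end{proof}

\subsection{Proof of Lemma \ref{lem:wells}}\label{app:wells}
We first work on the line. Put $\Theta=Q^{100}$, $k_i=\pi(i\lceil Q^{20}\rceil+\frac12)$ and $\mathsf E_i=k_i^2$. Choose $\mathsf V_0\in\Theta^2\cS(\Theta^2)$ with values in $[0,\Theta^2]$, equal to $0$ on $[0,1]$ and to $\Theta^2$ outside $[-\Theta^{-2},1+\Theta^{-2}]$.

For $|E-\mathsf E_i|\le2Q^{10}$ put $\varkappa_E=\sqrt{\Theta^2-E}$. Let $z_E$ be a real solution of $-z''+\mathsf V_0z=Ez$ that decays at $+\infty$. Integration across the thin transition layer gives $z_E(1)/z_E'(1)=O(1/\Theta)$. With $\mathsf a_i=(\#\Sigma_i)^{-1/2}$, we can therefore normalize $z_E$ so that
\[
z_E=\mathsf a_i\big[\sin k_i(1-y)+O(Q^{-20}\langle E-\mathsf E_i\rangle)\big]\quad\text{on }[0,1].
\]
To the left of the well, $z_E=a_Ee^{-\varkappa_Ey}+a'_Ee^{\varkappa_Ey}$ with $|a_E|,|a'_E|=\mathsf a_i(\frac12+o(1))$. In particular, $-\pa^2+\mathsf V_0$ has no spectrum in these windows.

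\smallskip\noindent\emph{Insertion of the eigenvalues.}
Let $z$ be the column of the $z_E$ with $E\in\bigcup_i(\mathsf E_i+\Sigma_i)$. Define
\[
\mathcal G(y)=1+\int_y^\infty zz^T,\qquad\mathsf V_1=\mathsf V_0-2(\log\det\mathcal G)'',\qquad u=\mathcal G^{-1}z.
\]
This is the double commutation method \cite{GT}. The spectrum of $-\pa^2+\mathsf V_1$ is that of $-\pa^2+\mathsf V_0$ together with the numbers $E$. The $u_E$ are the new orthonormal eigenfunctions. The modulus of the reflection coefficient is unchanged.

On $[0,1]$, the integrals with different indices $i$ are $O(Q^{-20})$. So, in operator norm,
\[
\mathcal G=\bigoplus_i\big(1+\mathsf a_i^2\varsigma_i(y)\mathbf 1\mathbf 1^T\big)+O(Q^{-14}),\qquad\varsigma_i(y)=\int_y^1\sin^2k_i(1-t)\,dt.
\]
Hence, for every $E$ in the $i$-th group,
\[
u_E=\frac{\mathsf a_i\sin k_i(1-y)}{1+\varsigma_i(y)}+O(Q^{-11})\quad\text{on }[0,1].
\]
This gives the asserted matrix elements of $\mathsf v$.

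\smallskip\noindent\emph{Decay.}
For $y\le-\frac12$ we have
\[
\mathcal G=\mathsf D\big(\mathcal C+O(e^{-\Theta|y|})\big)\mathsf D,\qquad\mathsf D={\rm diag}(a_Ee^{-\varkappa_Ey}),\qquad\mathcal C=\Big(\frac1{\varkappa_E+\varkappa_{E'}}\Big).
\]
The $\varkappa_E$ are $\Theta^{-2}$-separated and there are at most $Q^6$ of them. Cauchy's determinant formula gives $\|\mathcal C^{-1}\|\le\exp(Q^{13})$. Since $\log\det\mathsf D^2$ is affine, $\mathsf V_1-\Theta^2$ and each of its derivatives are $O(e^{-\Theta|y|/4})$ for $y\le-\frac12$. The same holds directly for $y\ge\frac32$.

\smallskip\noindent\emph{Derivative bounds.}
We apply the Zakharov--Faddeev trace formulas \cite{ZF} to the Schwartz potentials $q_k=\mathsf V_k-\Theta^2$, $k=0,1$. Let $I_j(q)=\int((\pa^jq)^2+\cdots)$ be the $j$-th KdV integral. The formulas express $I_j$ as a constant times $\sum\varkappa^{2j+3}$, taken over the eigenvalues $-\varkappa^2$, plus a term that depends only on the modulus of the reflection coefficient. Therefore
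\[
|I_j(q_1)|\le|I_j(q_0)|+C_jQ^6\Theta^{2j+3}\le C_j\Theta^{C(j+1)}.
\]
We have $I_0(q)=\|q\|_{L^2}^2$. The homogeneity of $I_j$ and the Gagliardo--Nirenberg inequality give
\[
\|\pa^jq\|_{L^2}^2\le2|I_j(q)|+C_j\|q\|_{L^2}^{(4j+6)/3}.
\]
So $\mathsf V_1$ is moderate.

\smallskip\noindent\emph{Passage to the circle.}
Let $\tilde\chi\in C_c^\infty((-2,3))$ equal $1$ on $[-1,2]$. Regard $\mathsf V=\Theta^2+\tilde\chi q_1$ as a function on $\T$. Outside $[-\frac12,\frac32]$, both $\mathsf V$ and $\mathsf V_1$ exceed $\frac9{10}\Theta^2$. So eigenfunctions with eigenvalue below $\Theta^2/2$, on the line or on the circle, are exponentially small outside $[-1,2]$.

Cutting off such an eigenfunction and multiplying it by $e^{\mp\ii j_0y}$ gives a quasimode of the other operator with negligible error. The two spectra therefore agree in the windows, with multiplicity, up to negligible errors. The eigenvalues there are $Q^{-2}$-separated, so the eigenfunctions agree as well, up to this factor. The factor does not affect the matrix elements of $\mathsf v$. \qed

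\end{document}
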